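\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\sT{\mathscr{T}}
\newcommand\cK{\mathcal{K}}
\newcommand\bH{\mathbf{H}}
\newcommand\kk{\mathbf{k}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator\Sh{Sh}
\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}

\title{On the symplectic classification of convex toric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
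The symplectomorphism type of an open convex toric domain in $\R^4$ determines its moment region up to reflection. In higher dimensions the corresponding statement holds for strictly convex domains, and fails in general. The invariant we use is the filtered Hochschild cohomology ring of the Tamarkin category.
\end{abstract}

\tableofcontents

\section{Introduction}

The standard torus action on $\C^n$ has moment map $\mu(w)=(\pi|w_1|^2,\dots,\pi|w_n|^2)$. Order $\R^n$ coordinatewise. By a \emph{convex region} we mean a nonempty bounded open convex set $\Omega\subseteq\R^n_{>0}$ which contains every point of $\R^n_{>0}$ lying below one of its points. The associated open \emph{convex toric domain} is
\[
X_\Omega:=\bigcup_{a\in\Omega}P(a),\qquad P(a):=\{w\in\C^n : \mu_i(w)<a_i \text{ for all } i\}.
\]
These are the interiors of the convex toric domains of \cite{GH}. We impose no regularity on the boundary. We call $\Omega$ \emph{strictly convex} if its outer boundary $\partial_+\Omega:=\partial\Omega\cap\R^n_{>0}$ contains no line segment.

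Permuting the coordinates of $\Omega$ does not change the symplectomorphism type of $X_\Omega$. The classification problem asks whether this is the only coincidence. For ellipsoids and for polydisks, the affirmative answer was one of the first applications of symplectic homology \cite{FHW}. Recently, Hutchings classified \emph{generic} convex toric domains in $\R^4$, using a chain model for equivariant symplectic homology; see the account in \cite[\S1.1]{LZ}. Li and Zhang \cite{LZ} have constructed a sheaf-theoretic chain model for toric domains in every dimension. We know of no earlier classification that dispenses with genericity, or that goes beyond special families in dimension greater than four.

The difficulty is one of labelling. Closed characteristics on $\partial X_\Omega$ come in families indexed by vectors $m\in\N^n$, with action given by the support function
\[
h(m):=\sup_{a\in\Omega}\langle m,a\rangle .
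\]
The function $h$ determines $\Omega$. But filtered symplectic cohomology, viewed additively, records actions and degrees without recording the vectors $m$. Even among smooth strictly convex regions in the plane, this loses information (Remark \ref{barcodes}).

\vspace{2mm}
We will recover the labels from the product. The tool is the Tamarkin category $\sT(U)$ of an open set $U\subseteq\C^n$. Kuo, Shende and Zhang \cite{KSZ} showed that its filtered Hochschild cohomology is dual to the trace of a microlocal projector, and agrees with filtered symplectic cohomology when $U$ has restricted contact type boundary. Their construction gives a ring for every open set, and the trace makes this ring computable. We obtain:

\begin{theorem}\label{four}
Let $\Omega,\Omega'\subseteq\R^2_{>0}$ be convex regions. Then $X_\Omega$ and $X_{\Omega'}$ are symplectomorphic if and only if $\Omega'$ is equal to $\Omega$ or to its reflection in the diagonal.
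\end{theorem}

\begin{theorem}\label{strict}
Let $\Omega,\Omega'\subseteq\R^n_{>0}$ be convex regions, at least one of them strictly convex. Then $X_\Omega$ and $X_{\Omega'}$ are symplectomorphic if and only if $\Omega$ and $\Omega'$ differ by a permutation of the coordinates.
\end{theorem}

The strict convexity hypothesis cannot be dropped:

\begin{proposition}\label{counter}
For every $n\geq3$ there are convex regions in $\R^n_{>0}$ which do not differ by a permutation, but whose toric domains are symplectomorphic.
\end{proposition}

Thus the classification holds for all convex toric domains in $\C^n$ exactly when $n\le2$. We do not attempt to list all the coincidences that occur for $n\geq3$.

\vspace{2mm}
Let us outline the argument. In \S\ref{sec:trace} we use the Fourier formula for the projector to exhibit monomials $x^m$ in Hochschild cohomology, and we use the trace to decide at which action levels they are nonzero. A symplectomorphism has no reason to preserve the span of these monomials. However, we show in \S\ref{sec:nil} that in characteristic three every even class is a combination of monomials plus a nilpotent class of bounded order. So the image of a power of the Frobenius, which is intrinsic, is a monomial algebra. In \S\ref{sec:mon}, conjugacy of maximal tori turns an isomorphism between two such algebras into a partially additive bijection between their exponents. In \S\ref{sec:rec} we show that this bijection is given by a permutation matrix. The examples are in \S\ref{sec:ex}.

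Several ingredients are borrowed. The projector and trace formulas for toric domains are due to Chiu \cite{Chiu} and Zhang \cite{Zhang}. The monomials are the sheaf counterparts of the Seidel elements \cite{Seidel} of loops in the torus. The passage from polydisks to $X_\Omega$ up to nilpotents imitates Quillen's $F$-isomorphism theorem \cite{Quillen}. Using maximal tori to compare monomial algebras is a device of Demushkin and of Bruns and Gubeladze \cite{BG}.

\section{Hochschild cohomology of an open set}\label{sec:hh}

Throughout, $\kk=\mathbb{F}_3$ and $n\ge2$, the case $n=1$ of Theorem \ref{strict} being settled by area. We write $e_i$ for the standard basis vectors and $|m|=\sum m_i$.

Let $\sT$ be the Tamarkin category of a point \cite[\S4]{KSZ}. We regard its objects as complexes of sheaves on $\R_t$. The tensor product is convolution, with unit $1=\kk_{[0,\infty)}$. We write $T_t$ for translation and $\tau_t:1\to T_t1$ for the canonical map, $t\geq0$. The objects $T_t1$ generate $\sT$.

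Identify $\C^n=T^*\R^n$. To an open $U\subseteq\C^n$ is associated a full $\sT$-linear subcategory $\sT(U)$ of $\Sh(\R^n;\sT)$, together with a projector $P_U\to\id$ onto it. We need the following facts from \cite[\S\S5--6]{KSZ}.
\begin{itemize}
\item If $U'\subseteq U$, then $\sT(U')\subseteq\sT(U)$.
\item We have $P_{U\times U'}=P_U\boxtimes P_{U'}$.
\item The quantization \cite{GKS} of a compactly supported Hamiltonian diffeomorphism $\psi$ is a $\sT$-linear autoequivalence of $\Sh(\R^n;\sT)$, which carries $\sT(U)$ onto $\sT(\psi U)$ for every $U$.
\end{itemize}

Let $\bH(U)\in\sT$ be the algebra of endomorphisms of the identity functor of $\sT(U)$, that is, its $\sT$-linear Hochschild cochains. We put
\[
H^j(U,t):=\Ext^j(1,T_t\bH(U))=\Ext^j(P_U,T_tP_U)=\Ext^j(P_U,T_t\,\id),
\qquad H(U):=\bigoplus_{j,t}H^j(U,t).
\]
We call $j$ the degree and $t$ the level. The ring $H(U)$ is graded commutative with respect to degree, by the Eckmann--Hilton argument.

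An element of $H(U)$ is a natural transformation $\id\to T_t[j]$. So it acts naturally on every $\sT$-linear functor with values in $\sT(U)$. It also restricts to subcategories, which gives ring homomorphisms $H(U)\to H(U')$ for $U'\subseteq U$. A Hamiltonian diffeomorphism $\psi$ as above gives ring isomorphisms $H(U)\cong H(\psi U)$ commuting with the restrictions. All these maps preserve the elements $\tau_t$.

The trace of a functor with kernel $K$ is $\Gamma_c(\R^n;\Delta^*K)\in\sT$. By \cite[\S\S7.1, 7.4]{KSZ}, the object $\bH(U)$ is the dual of $\Tr(P_U)$, shifted by $[-n]$. In particular
\begin{equation}\label{duality}
H^*(U,t)=H^*\Hom(\Tr(P_U)_t,\kk[-n]).
\end{equation}
Here the morphism $y:P_U\to T_t\,\id[j]$ corresponds to the stalk of $\Tr(y)$ at $t$.

\section{Trace of a convex toric domain}\label{sec:trace}

\subsection{Projector via Fourier transform}

For $G\in\Sh(\R^n_\zeta)$, let $\widehat G\in\Sh(\R^n_z;\sT)$ be its Fourier--Sato--Tamarkin transform, defined by the kernel $\kk_{\{t\geq\langle z,\zeta\rangle\}}[n]$. Write $\square_m:=m+[0,1)^n$. We recall the following results, with the sign of $z$ chosen to suit our purposes.

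\begin{theorem}[{\cite[\S\S3--4]{Chiu}, \cite[\S\S2--3]{Zhang}; see also \cite[\S6.1]{KSZ}}]\label{fourier}
The time-one flows of $-\langle z,\mu\rangle$, for $z\in\R^n$, are quantized by a family of kernels $\cK\in\Sh(\R^n_z\times\R^n\times\R^n;\sT)$. It is the external product of $n$ copies of the family for $n=1$, and has these properties.
\begin{enumerate}
\item We have $\cK_0=\id$, and $\cK_{z+e_i}\cong\cK_z[-2]$ as families.
\item The fibrewise trace of $\cK$ is $\bigoplus_{m\in\Z^n}\kk_{\square_m}\boxtimes1\,[-n-2|m|]$.
\item For $F\in\Sh(\R^n_z;\sT)$, let $\Phi(F)$ be the compactly supported pushforward of $\cK\otimes F$ along $\R^n_z$. Then $\Phi(\widehat{\kk_W})=P_{\mu^{-1}(W)}$ for open $W\subseteq\R^n_\zeta$, compatibly with inclusions of open sets.
\end{enumerate}
\end{theorem}

To fix conventions: for $n=1$ and $0<z<\frac12$, the kernel $\cK_z$ is the constant sheaf on the set where $2t\sin2\pi z\geq(q^2+q'^2)\cos2\pi z-2qq'$. On the diagonal this reads $t\geq-q^2\tan\pi z$, so the trace is $1[-1]$.

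Now let $\Omega$ be a convex region, and put $W_\Omega:=\Omega-\R^n_{\geq0}$. This set is open and convex, and $\mu^{-1}(W_\Omega)=X_\Omega$. The intersection of an open convex set with a closed half-space has no compactly supported cohomology, unless it is the whole set. Hence
\[
P_{X_\Omega}=\Phi(\kk_{C_\Omega}),\qquad C_\Omega:=\{(z,t): z\geq0,\ t\geq h(z)\}.
\]
The map to the identity functor is induced by restriction to $\{0\}\times[0,\infty)\subseteq C_\Omega$. Taking traces gives
\begin{equation}\label{trace}
\Tr(P_{X_\Omega})_t=\bigoplus_{m\in\N^n}\Gamma_c(D_t\cap\square_m;\kk)[-n-2|m|],
\qquad D_t:=\{z\geq0:h(z)\leq t\}.
\end{equation}
The set $D_t$ is compact and convex. It contains every $z\geq0$ lying below one of its points.

\subsection{Monomials}

Let $m\in\N^n$ and $t\geq h(m)$. Since $C_\Omega$ is a closed convex cone, $C_\Omega+(m,t)$ is a closed subset of it. Restriction to this subset, followed by Theorem \ref{fourier}(1), defines a morphism $P_{X_\Omega}\to T_tP_{X_\Omega}[-2|m|]$. We call it the \emph{monomial}
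\[
x^m_t\in H^{-2|m|}(X_\Omega,t).
\]
By construction,
\begin{equation}\label{product}
x^0_t=\tau_t,\qquad x^m_t\,x^{m'}_{t'}=x^{m+m'}_{t+t'}.
\end{equation}
Restriction to a smaller convex toric domain sends $x^m_t$ to $x^m_t$.

\begin{lemma}\label{monomials}
The monomial $x^m_t$ is nonzero if and only if $t<\min_ih(m+e_i)$. The nonzero monomials are linearly independent.
\end{lemma}

\begin{proof}
The composite of $x^m_t$ with the map to the identity is induced by restriction to $\{m\}\times[t,\infty)$. So under \eqref{duality} and \eqref{trace}, the class $x^m_t$ is evaluation at the point $z=m$. It vanishes on every summand other than the one indexed by $m$, which gives the independence.

On that summand, evaluation is nonzero exactly when the convex set $D_t\cap\square_m$ is compact. This happens exactly when $D_t$ misses the faces $z_i=m_i+1$ of the closed cube, that is, when it contains none of the points $m+e_i$.
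\end{proof}

\section{Nilpotence}\label{sec:nil}

We show that the monomials account for all of $H(X_\Omega)$ up to nilpotents of bounded order. The polydisk $P(a)$ is itself a convex toric domain, with $h(m)=\langle m,a\rangle$. We treat it first.

\subsection{Polydisks}

Let $I(a)\subseteq H(P(a))$ be the ideal generated by the elements of odd degree. Restriction to a smaller polydisk respects these ideals.

\begin{lemma}\label{polydisk}
We have $I(a)^n=0$. The quotient $H(P(a))/I(a)$ has as a basis the monomials $x^m_t$ with
\[
\langle m,a\rangle\leq t<\langle m,a\rangle+\min\nolimits_i a_i .
\]
\end{lemma}

\begin{proof}
Begin with a disk $P(b)\subseteq\C$. Half-open intervals have no compactly supported cohomology, so \eqref{trace} gives
\[
\Tr(P_{P(b)})=\bigoplus_{j\geq0}\kk_{[jb,(j+1)b)}[-1-2j].
\]
Thus $H(P(b))$ has basis $\tau_sx^j$, for $0\leq s<b$ and $j\geq0$, where $x=x^1_b$. Moreover $\tau_b=0$. So the unit $1\to\bH(P(b))$ extends to the cone $N_b$ of $\tau_b:T_{-b}1\to1$. Multiplying by the powers of $x$, we obtain a map
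\begin{equation}\label{disk}
\bigoplus_{j\geq0}T_{-jb}N_b[2j]\longrightarrow\bH(P(b)).
\end{equation}
It induces an isomorphism on $\Ext^*(1,T_t-)$ for all $t$, and so is an isomorphism.

Now order the coordinates so that $a_1$ is smallest. Let $U=P(a_1,\dots,a_{i-1})$ and $b=a_i$, for some $i\geq2$. The external product
\[
\bH(U)\otimes\bH(P(b))\to\bH(U\times P(b))
\]
is a map of algebras, and we claim it is an isomorphism. Traces are multiplicative, so it is enough to see that duality commutes with the tensor product here. This holds because each $\kk_{[jb,(j+1)b)}$ is dualizable, and all the direct sums involved are locally finite on $\R_t$, hence are also products.

The $\bH(U)$-module $\bH(U)\otimes N_b$ is the cone of the map of free rank one modules given by $\tau_b\in H(U)$. This element is zero, because $b\geq a_1$. So the module is free on two generators: the unit, and a class $\theta_i$ of degree $-1$. By \eqref{disk}, it follows that $H(U\times P(b))$ is a free $H(U)$-module with basis $x_i^j$ and $x_i^j\theta_i$, where $j\geq0$ and $x_i=x^{e_i}_{a_i}$.

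Inductively, $H(P(a))$ is free over $H(P(a_1))$, with basis the products of monomials in $x_2,\dots,x_n$ with squarefree monomials in $\theta_2,\dots,\theta_n$. The characteristic is odd, so $\theta_i^2=0$. Therefore $I(a)=(\theta_2,\dots,\theta_n)$, and both assertions follow.
\end{proof}

\subsection{Descent from polydisks}

\begin{lemma}\label{descent}
Let $y\in H(X_\Omega)$ be homogeneous. If $y$ restricts to zero on $P(a)$ for every $a\in\Omega$, then $y^{2^n}=0$.
\end{lemma}

\begin{proof}
Say that a class \emph{kills} a functor with values in $\sT(X_\Omega)$ if it acts on that functor by zero. This property passes to shifts and direct sums. If $y^r$ kills both the source and the target of a morphism, then $y^{2r}$ kills its cone. For open $W\subseteq W_\Omega$, write $P^W=\Phi(\widehat{\kk_W})$. The functor $G\mapsto\Phi(\widehat G)$ is exact and preserves colimits.

Call $W$ an \emph{$r$-staircase} if it is a finite union of orthants $\prod_i(-\infty,a_i)$, whose corners $a$ lie in $\Omega$ and all have the same last $n-r$ coordinates. We claim that $y^{2^{r-1}}$ kills $P^W$ for every $r$-staircase $W$. For $r=1$, the set $W$ is a single orthant, and this is the hypothesis.

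For $r>1$, suppress the last $n-r$ coordinates and write
\[
W=\bigcup_{j=1}^lW_j\times(-\infty,b_j),\qquad b_1<\dots<b_l,\quad W_1\supseteq\dots\supseteq W_l\subseteq\R^{r-1}.
\]
Here the $b_j$ are the $r$-th coordinates of the corners. The indices $j$ for which a given point lies in the $j$-th term form an interval. So there is an exact sequence
\[
0\to\bigoplus_{j<l}\kk_{W_{j+1}\times(-\infty,b_j)}\to\bigoplus_{j\le l}\kk_{W_j\times(-\infty,b_j)}\to\kk_W\to0 .
\]
The sets appearing in its first two terms are $(r-1)$-staircases. This proves the claim.

Finally, $W_\Omega$ is the union of an increasing sequence of $n$-staircases. So $P_{X_\Omega}$ is a mapping telescope: it is the cone of a morphism between direct sums of functors killed by $y^{2^{n-1}}$.
\end{proof}

\begin{proposition}\label{nil}
For every $y\in H^{-2d}(X_\Omega,t)$ there is a linear combination $r$ of monomials $x^m_t$, with $|m|=d$, such that $(y-r)^{n2^n}=0$.
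\end{proposition}

\begin{proof}
Fix $m$ with $|m|=d$, and consider
\[
O_m:=\{a\in\Omega: t<\langle m,a\rangle+\min\nolimits_ia_i\}.
\]
This set is open, and it is convex because the minimum is concave. For $a\in O_m$, let $c_m(a)$ be the coefficient of $x^m_t$ in the image of $y$ in $H(P(a))/I(a)$, with respect to the basis of Lemma \ref{polydisk}. If $\langle m,a\rangle>t$, there is no such monomial, and we put $c_m(a)=0$.

Restriction takes each monomial to the monomial of the same name. Hence $c_m(a')=c_m(a)$ whenever $a'\leq a$ are both in $O_m$. So $c_m$ is locally constant, and therefore constant. We take it to be zero if $O_m$ is empty. If $h(m)>t$, then some $a\in\Omega$ has $\langle m,a\rangle>t$. This point lies in $O_m$, so $c_m=0$.

We may therefore put $r=\sum_{h(m)\leq t}c_mx^m_t$. Then $y-r$ restricts to an element of $I(a)$ for every $a\in\Omega$. Now apply Lemma \ref{descent} to $(y-r)^n$.
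\end{proof}

\subsection{The image of the Frobenius}

Fix a power $q$ of $3$ with $q\geq n2^n$. For any open $U\subseteq\C^n$, define
\[
F_d(U,t):=\{y^q: y\in H^{-2d}(U,t)\}\subseteq H^{-2qd}(U,qt).
\]
Even classes commute, so this is a $\kk$-linear subspace. There are products $F_d(U,t)\otimes F_{d'}(U,t')\to F_{d+d'}(U,t+t')$. There are also transition maps $F_d(U,t)\to F_d(U,t+s)$ for $s\geq0$, given by multiplication by $\tau_{qs}$. Restrictions and Hamiltonian diffeomorphisms respect this structure.

For a convex region $\Omega$, put
\[
g(m):=\min\nolimits_ih(m+e_i/q),\qquad \xi^m_t:=x^{qm}_{qt}\quad(t\geq h(m)).
\]

\begin{corollary}\label{frobenius}
The space $F_d(X_\Omega,t)$ has as a basis the $\xi^m_t$ with $|m|=d$ and $h(m)\leq t<g(m)$. We have $\xi^m_t=0$ for $t\geq g(m)$, and $\xi^m_t\xi^{m'}_{t'}=\xi^{m+m'}_{t+t'}$. The transition maps send $\xi^m_t$ to $\xi^m_{t+s}$.
\end{corollary}

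\begin{proof}
In the notation of Proposition \ref{nil}, we have $y^q=r^q=\sum c_m\xi^m_t$. The rest is Lemma \ref{monomials} and \eqref{product}.
\end{proof}

\section{Comparison of exponents}\label{sec:mon}

Let
\[
S:=\{m\in\N^n\setminus\{0\}:h(m)<g(m)\}.
\]
We say that $m,m'\in S$ are \emph{linked} if $h(m)+h(m')<g(m+m')$. In that case $m+m'\in S$, since $h$ is subadditive. For a second region $\Omega'$, we write $h'$, $g'$, $S'$ for the corresponding data.

\begin{proposition}\label{beta}
If $X_\Omega$ and $X_{\Omega'}$ are symplectomorphic, there is a bijection $\beta:S\to S'$ such that:
\begin{enumerate}
\item $|\beta m|=|m|$, $h'(\beta m)=h(m)$ and $g'(\beta m)=g(m)$;
\item $\beta(m+m')=\beta m+\beta m'$ whenever $m,m'$ are linked, and likewise for $\beta^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to construct, for each $D$, a bijection with these properties in the range $|m|\leq D$. Indeed, there are finitely many such bijections for each $D$, so K\"onig's lemma then gives a compatible sequence of them.

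Choose finite sets $L_1,\dots,L_D\subseteq\R_{>0}$ such that $L_d+L_{d'}\subseteq L_{d+d'}$ for $d+d'\le D$, and such that $L_d$ contains the values of $h,g,h',g'$ at all $m$ with $|m|=d$. Set
\[
A(U):=\bigoplus_{d=1}^D\ \bigoplus_{t\in L_d}F_d(U,t).
\]
This is a bigraded algebra without unit, in which products with $d+d'>D$ are declared zero. We equip it with the transition maps between the levels in each $L_d$.

\emph{Step 1: $A(X_\Omega)\cong A(X_{\Omega'})$.} By Corollary \ref{frobenius}, a basis of $F_d(X_{\lambda\Omega},t)$ is indexed by the $m$ with $h(m)\leq t/\lambda<g(m)$. Only finitely many $m$ and $t$ are involved. So the restriction $A(X_\Omega)\to A(X_{\lambda\Omega})$ is an isomorphism for all $\lambda<1$ close enough to $1$. The same holds for $\Omega'$.

Let $f:X_\Omega\to X_{\Omega'}$ be a symplectomorphism. Choose successively $\lambda_0$, $\lambda'$, $\lambda<1$, all close enough to $1$, with
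\[
f(X_{\lambda_0\Omega})\subseteq X_{\lambda'\Omega'}\subseteq f(X_{\lambda\Omega})\subseteq X_{\Omega'} .
\]
The domain $X_\Omega$ is star-shaped. So by the extension after restriction principle \cite[Appendix A]{Schlenk}, the map $f$ agrees on $X_{\lambda\Omega}$ with a compactly supported Hamiltonian diffeomorphism. We obtain maps
\[
A(X_{\Omega'})\to A(X_{\lambda\Omega})\to A(X_{\lambda'\Omega'})\to A(X_{\lambda_0\Omega}).
\]
The composite of any two consecutive arrows is a restriction map of the kind just considered, hence an isomorphism. So all three arrows are isomorphisms.

\emph{Step 2: the isomorphism can be made monomial.} Extend scalars to $\bar\kk$. Let $G$ be the group of bigraded algebra automorphisms of $A(X_\Omega)$ which commute with the transition maps. It is a linear algebraic group. The torus $(\bar\kk^\times)^n$ maps to $G$, acting on $\xi^m_t$ by the character $m$. Within each bigraded piece these characters are distinct.

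Take a maximal torus $Z\subseteq G$ containing the image. It commutes with that image, so its weight spaces in each bigraded piece are exactly the lines spanned by the $\xi^m_t$. Choose a maximal torus $Z'$ for $\Omega'$ in the same way. Maximal tori are conjugate \cite[Cor.~11.3]{Borel}. So, after composing with an element of $G$, the isomorphism of Step 1 carries $Z$ to $Z'$. It then carries monomial lines to monomial lines.

\emph{Step 3.} Each $m\in S$ with $|m|=d\le D$ gives a maximal chain of monomial lines joined by nonzero transition maps. The chain begins at level $h(m)$, and first vanishes at level $g(m)$; both levels belong to $L_d$. The isomorphism matches the chains for $\Omega$ with those for $\Omega'$. This defines $\beta$ and proves (1).

If $m$ and $m'$ are linked, then $\xi^m_{h(m)}\xi^{m'}_{h(m')}$ is a nonzero element of the chain of $m+m'$. Its image therefore lies both in the chain of $\beta(m+m')$ and in that of $\beta m+\beta m'$. The same reasoning applies to $\beta^{-1}$. This proves (2).
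\end{proof}

\section{Reconstruction of the moment region}\label{sec:rec}

We now fix $\beta$ as in Proposition \ref{beta}. The rest of the argument is convex geometry.

By a \emph{maximizer} for $z\geq0$ we mean a point $\eta\in\overline\Omega$ with $\langle z,\eta\rangle=h(z)$. If $\eta$ is a maximizer for $m$, then
\begin{equation}\label{lifetime}
g(m)\geq h(m)+\tfrac1q\min\nolimits_i\eta_i .
\end{equation}
Define
\[
\ell(m):=\lim_{k\to\infty}q\,\bigl(g(km)-h(km)\bigr)=\min\nolimits_i\ \max\{\eta_i:\eta\text{ is a maximizer for }m\}.
\]
The second equality is the formula for one-sided derivatives of a support function. Define $\ell'$ likewise for $\Omega'$.

Suppose that a nonzero $m\in\N^n$ has a maximizer in $\R^n_{>0}$. By \eqref{lifetime}, all positive multiples of $m$ lie in $S$, and they are linked to each other. Hence
\begin{equation}\label{homogeneous}
\beta(km)=k\,\beta m,\qquad \ell'(\beta m)=\ell(m)>0 .
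\end{equation}

\subsection{Strictly convex regions}

Assume that $\Omega$ is strictly convex. Let $O$ be the cone of nonzero $z\geq0$ having a maximizer in $\partial_+\Omega$. We record its properties.

Each $z\in O$ has positive coordinates and a unique maximizer, since otherwise $\partial_+\Omega$ would contain a segment. Maximizers depend upper semicontinuously on $z$. So $O$ is open, and $h$ is $C^1$ on $O$, with $\nabla h(z)$ the maximizer.

The map $\nabla h:O\to\partial_+\Omega$ is surjective and has convex fibres. It is proper on the slice $|z|=1$. Since $\partial_+\Omega$ is connected, so is $O$.

\begin{lemma}\label{linear}
There is an invertible matrix $B$ such that $\beta m=Bm$ for all $m\in O\cap\N^n$.
\end{lemma}

\begin{proof}
Fix $z\in O$ and put $\zeta=\nabla h(z)$. Choose $\delta>0$ with $2\delta<(\min_i\zeta_i-\delta)/q$. Let $V\subseteq O$ be an open convex cone containing $z$, on which $\|\nabla h-\zeta\|<\delta$.

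Let $m,m'\in V$ be lattice points, with maximizers $\eta,\eta'$. Testing $h(m+m')$ against $(\eta+\eta')/2$ gives
\[
h(m)+h(m')-h(m+m')\leq\tfrac12\langle\eta-\eta',m-m'\rangle\leq\delta\,\|m-m'\|.
\]
Together with \eqref{lifetime}, this shows that $m$ and $m'$ are linked whenever $\|m-m'\|\leq2$. Therefore
\[
\beta(m)+\beta(m+e_i+e_j)=\beta(2m+e_i+e_j)=\beta(m+e_i)+\beta(m+e_j),
\]
provided that $m$, $m+e_i$, $m+e_j$ and $m+e_i+e_j$ lie in $V$. Here $i=j$ is allowed. In other words, the second differences of $\beta$ vanish.

Take an open convex cone $V_1\ni z$ whose closure lies in $V\cup\{0\}$. Any two lattice points of $V_1$ that are far from the origin can be joined by a lattice path staying far from $\partial V$. So $\beta$ is affine on such points. By \eqref{homogeneous}, it is linear on all lattice points of $V_1$.

The matrices obtained in this way agree on overlaps, and $O$ is connected. The resulting integer matrix $B$ is invertible because $\beta$ is injective.
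\end{proof}

\begin{proof}[Proof of Theorem \ref{strict}]
We may assume that $\Omega$ is the strictly convex region. By Proposition \ref{beta}(1), homogeneity and continuity, we have $h'(Bz)=h(z)$ on $O$. The set $BO$ is an open cone in the positive orthant. So $h'$ is differentiable there, and
\[
\nabla h'(Bz)=M\,\nabla h(z),\qquad M:=(B^{-1})^{\mathsf T}.
\]
Now \eqref{homogeneous} says that
\begin{equation}\label{min}
\min\nolimits_i(M\zeta)_i=\min\nolimits_i\zeta_i
\end{equation}
for $\zeta=\nabla h(m)$ with $m\in O\cap\N^n$. By continuity, \eqref{min} holds on all of $\partial_+\Omega$. By homogeneity, it then holds on all of $\R^n_{>0}$.

On the open set where $\zeta_j$ is the smallest coordinate, \eqref{min} forces some row of $M$ to be $e_j$. This is true for every $j$, so $M$ is a permutation matrix.

Finally, each $M\nabla h(z)$ is a maximizer for $\Omega'$, so $M(\partial_+\Omega)\subseteq\partial_+\Omega'$. Every ray in the open orthant meets each outer boundary exactly once. Hence $\Omega'=M\Omega$.
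\end{proof}

\subsection{Dimension four}

Let $n=2$, and let $\Omega$ be an arbitrary convex region. Define the \emph{slope} of $m$ to be $m_1/|m|\in[0,1]$, and put $\varphi(s)=h(s,1-s)$. This function is convex and Lipschitz, say with constant $L$.

Let $(a,0)$ and $(0,b)$ be the endpoints of $\partial_+\Omega$. The point $(0,b)$ is a maximizer for the slopes in some interval $[0,s_0]$, and $(a,0)$ is a maximizer for those in some $[s_1,1]$. Put $I=(s_0,s_1)$. We will use four elementary facts.
\begin{itemize}
\item The interval $I$ is empty exactly when $\Omega$ is a triangle.
\item For slopes in a compact subinterval of $I$, all maximizers lie in a compact subset of $\R^2_{>0}$.
\item For slopes in $(0,s_0)$ or in $(s_1,1)$, we have $\ell=0$.
\item If $I$ is nonempty, then $I$ and $\varphi|_I$ determine $\varphi$, and hence $\Omega$. Indeed, $\varphi$ is a multiple of $1-s$ on $[0,s_0]$, and a multiple of $s$ on $[s_1,1]$.
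\end{itemize}
Let $I'$ be the corresponding interval for $\Omega'$.

\begin{lemma}\label{farey}
Let $J\subseteq I$ be a nondegenerate compact interval with rational endpoints. Then $J$ can be cut into finitely many closed intervals with rational endpoints, such that on the lattice points with slope in any one of them, $\beta$ is given by an integer matrix.
\end{lemma}

\begin{proof}
By \eqref{lifetime}, there is $c>0$ with $g-h\geq c$ at all lattice points with slope in $J$. Let $m,m'$ be a basis of $\Z^2$ consisting of such points. Let $s,s',s''$ be the slopes of $m$, $m'$ and $m+m'$. Then
\[
|m|\,|s-s''|=|m'|\,|s'-s''|=\frac1{|m|+|m'|},
\]
and consequently
\[
h(m)+h(m')-h(m+m')=|m|\bigl(\varphi(s)-\varphi(s'')\bigr)+|m'|\bigl(\varphi(s')-\varphi(s'')\bigr)\leq\frac{2L}{|m|+|m'|}.
\]
Thus $m$ and $m'$ are linked as soon as $|m|+|m'|>2L/c$.

Cut $J$ at the Farey fractions of a sufficiently large order. Then every piece is spanned by a basis satisfying this inequality. The inequality persists when $(m,m')$ is replaced by $(m,m+m')$ or by $(m+m',m')$. Repeating these replacements produces every primitive vector in the cone spanned by $m$ and $m'$. So $\beta$ is linear on the primitive vectors of this cone. By \eqref{homogeneous}, it is linear on all of its lattice points.
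\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Suppose first that $I$ is nonempty. Let $B$ be the matrix on one of the pieces given by Lemma \ref{farey}. It is invertible, because $\beta$ is injective. So it carries the interior of the piece to an open interval of slopes. By \eqref{homogeneous}, we have $\ell'>0$ at the lattice points with slope in that interval. Hence the interval lies in $I'$, and in particular $I'$ is nonempty.

Apply Lemma \ref{farey} to $\beta^{-1}$. It shows that $B^{-1}$ is also an integer matrix, so $\det B=\pm1$. Since $|Bm|=|m|$, the matrix $B$ acts on slopes by $s\mapsto\gamma\pm s$ for some $\gamma\in\Z$. This map sends an open subinterval of $(0,1)$ into $(0,1)$. So it is $s\mapsto s$ or $s\mapsto1-s$; that is, $B$ is the identity or the reflection.

The matrices on two adjacent pieces agree on their common ray. If they were different, this ray would have slope $\frac12$, and the images of the two pieces would overlap. That contradicts the injectivity of $\beta$. Hence a single matrix serves for all of $I$.

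After reflecting $\Omega'$ if necessary, this matrix is the identity. Then $I\subseteq I'$, and $\varphi'=\varphi$ on $I$. By symmetry, $\beta^{-1}$ is given by a single matrix on $I'$. That matrix must be the identity, so $I'\subseteq I$. We conclude that $\Omega=\Omega'$.

If $I$ is empty, then so is $I'$, by the above argument with the two regions exchanged. Both domains are then ellipsoids. An ellipsoid in $\R^4$ is determined by its Gromov width and its volume.
\end{proof}

\section{Examples}\label{sec:ex}

The following construction twists by a unitary transformation which depends on the moment map. It is close in spirit to the symmetric probes of \cite{ABM,Brendel}.

\begin{proof}[Proof of Proposition \ref{counter}]
In $\R^n_{>0}$, with $n\geq3$, let
\begin{align*}
\Omega&=\{\zeta_1+\dots+\zeta_n<10,\quad \zeta_1<9,\quad \zeta_1+2\zeta_3<18\},\\
\Omega'&=\{\zeta_1+\dots+\zeta_n<10,\quad \zeta_1<9,\quad \zeta_2+2\zeta_3<18\}.
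\end{align*}
Each inequality defines a facet. A permutation carrying $\Omega$ to $\Omega'$ would have to fix $e_1$ and to send $e_1+2e_3$ to $e_2+2e_3$. This is impossible.

In both regions, the first inequality implies the second when $\zeta_3\geq1$, and it implies the third when $\zeta_3\leq8$. Choose a smooth function $\chi$ which equals $0$ on $(-\infty,2]$ and $1$ on $[7,\infty)$. Consider the Hamiltonian
\[
\chi(\mu_3)\cdot\frac\pi4\,|w_1-w_2|^2 .
\]
Its flow preserves $\mu_1+\mu_2$ and each $\mu_j$ with $j\geq3$, so it is complete. Its time-one map is the identity where $\mu_3\leq2$, and exchanges $w_1$ and $w_2$ where $\mu_3\geq7$. For $2\leq\mu_3\leq7$, both domains are defined by the first inequality alone, and the flow preserves that inequality. So the time-one map carries $X_\Omega$ onto $X_{\Omega'}$.
\end{proof}

\begin{remark}\label{barcodes}
Let us explain why the product was needed. The complex $\Gamma_c(D_t\cap\square_m)$ in \eqref{trace} computes the cohomology of the convex set $D_t\cap\overline{\square}_m$ relative to its intersection with the faces $z_i=m_i+1$. Each intersection of these faces meets $D_t$ in a convex set, which is nonempty exactly when its lowest vertex lies in $D_t$. So the contribution of $m$ to the barcode of the trace depends only on $|m|$ and on the values of $h$ at the vertices of the cube.

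Start from a symmetric planar region whose outer boundary is smooth and has nonvanishing curvature. Choose short intervals $J_1,J_2\subseteq I\cap(0,\frac12)$ around distinct irrational slopes. We may arrange that no unit lattice square has vertices with slopes in two different intervals among $J_1$, $J_2$, $1-J_1$ and $1-J_2$. Let $\rho_1,\rho_2$ be small nonzero bump functions supported in $J_1,J_2$. Then
\[
\varphi(s)+\rho_1(s)+\rho_2(s)\qquad\text{and}\qquad\varphi(s)+\rho_1(s)+\rho_2(1-s)
\]
define strictly convex regions. Their traces have the same barcode, because the contributions of the squares are merely permuted. But the regions are neither equal nor reflections of each other. By Theorem \ref{four}, their toric domains are not symplectomorphic.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ABM} M.~Abreu, M.~S.~Borman and D.~McDuff, \emph{Displacing Lagrangian toric fibers by extended probes}, Algebr. Geom. Topol. 14 (2014).

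\bibitem{Borel} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Springer, 1991.

\bibitem{Brendel} J.~Brendel, \emph{Hamiltonian classification of toric fibres and symmetric probes}, preprint, 2023.

\bibitem{BG} W.~Bruns and J.~Gubeladze, \emph{Polytopes, rings, and $K$-theory}, Springer, 2009.

\bibitem{Chiu} S.-F.~Chiu, \emph{Nonsqueezing property of contact balls}, Duke Math. J. 166 (2017).

\bibitem{FHW} A.~Floer, H.~Hofer and K.~Wysocki, \emph{Applications of symplectic homology I}, Math. Z. 217 (1994).

\bibitem{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

\bibitem{GH} J.~Gutt and M.~Hutchings, \emph{Symplectic capacities from positive $S^1$-equivariant symplectic homology}, Algebr. Geom. Topol. 18 (2018).

\bibitem{KSZ} C.~Kuo, V.~Shende and B.~Zhang, \emph{On the Hochschild cohomology of Tamarkin categories}, arXiv preprint, 2023.

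\bibitem{LZ} W.~Li and B.~Zhang, \emph{Capacities from the Chiu--Tamarkin complex II: Product formula and toric domains}, arXiv:2611.21220.

\bibitem{Quillen} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. 94 (1971).

\bibitem{Schlenk} F.~Schlenk, \emph{Embedding problems in symplectic geometry}, de Gruyter, 2005.

\bibitem{Seidel} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. 7 (1997).

\bibitem{Zhang} B.~Zhang, \emph{Capacities from the Chiu--Tamarkin complex}, J. Symplectic Geom. 22 (2024).

\end{thebibliography}

\end{document}
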